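\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Fp}{\mathbf{F}}
\newcommand{\Ee}{\mathbf{E}}
\newcommand{\sh}[1]{\mathcal{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Kl}{Kl}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{An inverse theorem for Gowers norms of Galois-twisted trace functions}
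\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Evaluate the trace function of an $\ell$-adic sheaf at
$(\sigma_1x,\ldots,\sigma_mx)$, where the $\sigma_j$ are arbitrary
automorphisms of a finite field $\Fp_q$. The result may have conductor
far larger than $\sqrt q$, so that Deligne's bound is trivial. We prove
a form of the Riemann Hypothesis for all such functions. We deduce an
inverse theorem with linear bounds for their Gowers norms, uniform in
the field, its characteristic and the automorphisms. We also obtain
explicit functions of very large conductor whose Gowers norms are
within a factor $q^{\varepsilon}$ of those of a random function.
\end{abstract}

\maketitle

\section{Introduction}

Fouvry, Kowalski and Michel~\cite{fkm} showed that a trace function
over $\Fp_p$ has very small Gowers norms once a few polynomial phases
are removed. Their theorem has two limitations. The first, which they
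point out, is that the field must be prime. The second is shared with
most applications of the Riemann Hypothesis over a field with $q$
elements: the conductor must be a small power of $q$. Even the mean
value is out of reach once the conductor exceeds $\sqrt q$.

Over a field $k$ with $q=p^n$ elements these two points are related.
Gowers norms see only the additive group of $k$. For this group,
$x\mapsto x^{p^a}$ is a linear map and $x\mapsto x^{1+p^a+p^b}$ is a
cubic one, whatever the sizes of $a$ and $b$. A theory suited to Gowers
norms should therefore allow automorphisms of $k$ at no cost. We give
such a theory here, beginning with a statement that involves no sheaves.

A \emph{polynomial phase of degree $<d$} on a finite $\Fp_p$-vector
space $V$ is a function $e^{2\pi iP}$, where all $d$-fold differences of
$P\colon V\to\mathbf{R}/\Zz$ vanish.

\begin{theorem}\label{th-explicit}
For every $c\geq1$ there is $\delta>0$ with the following property. Let
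$k$ be any finite field, of order $q$ and characteristic $p$, and let
$\chi$ and $\psi$ be a multiplicative and an additive character of $k$.
Let $f_1,f_2,g_1,g_2\in k[X]$ have at most $c$ monomials each, and
suppose that every exponent has sum of digits at most $c$ in base $p$.
Put
$$
\varphi(x)=\chi\Bigl(\frac{f_1(x)}{f_2(x)}\Bigr)
\psi\Bigl(\frac{g_1(x)}{g_2(x)}\Bigr)
$$
if $(f_1f_2g_2)(x)\neq0$, and $\varphi(x)=0$ otherwise. Then, for each
$d\geq1$, either $\varphi$ agrees on its support with a polynomial phase
of degree $<d$, or
$$
\|\varphi\|_{U_d}^{2^d}\ll_{c,d}q^{-\delta}.
$$
If $g_1=0$, the phase in the first alternative can be taken constant.
\end{theorem}

\begin{remark}
Nothing is assumed about the degrees. For $d=1$, the theorem says that
the character sum $\sum\varphi(x)$ saves a power of $q$ unless all its
non-zero terms are equal.
\end{remark}

We turn to general sheaves. Fix a prime $\ell\neq p$ and an
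identification of $\bar{\mathbf{Q}}_\ell$ with $\Cc$. Call a sheaf $K$
on an affine space over $k$ \emph{admissible} if it is the extension by
zero of a lisse sheaf, pointwise pure of weight $0$, on the complement
of the zeros of a non-zero polynomial $g$. It has \emph{size at most $c$}
if its rank, the degree of $g$, and its complexity in the sense
of~\cite{qst} are at most $c$. Complexity is the analogue of the
conductor in several variables; its properties are listed in
Section~\ref{sec-prelim}.

Given $K$ on $(\Aa^N)^m$, with trace function $t_K$, and automorphisms
$\sigma_1,\ldots,\sigma_m$ of $k$, we form the \emph{twisted trace
function}
\begin{equation}\label{eq-twisted}
t(x)=t_K(\sigma_1x,\ldots,\sigma_mx),\qquad x\in k^N.
\end{equation}
We write $\|\varphi\|_{u_d}$ for the supremum of
$|\Ee\,\varphi\bar\theta|$ over polynomial phases $\theta$ of degree
$<d$. One always has $\|\varphi\|_{u_d}\leq\|\varphi\|_{U_d}$. Our main
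result reverses this inequality for twisted trace functions.

\begin{theorem}[Inverse theorem]\label{th-inverse}
Let $c,d,m,N\geq1$ and $\delta=1/(3m^4)$. Let $k$ be any finite field,
let $K$ be admissible of size at most $c$ on $(\Aa^N)^m$, and let $t$ be
given by~\eqref{eq-twisted} for arbitrary automorphisms $\sigma_j$. Then
$t=t_1+t_2$, where
$$
\|t_1\|_{U_d}^{2^d}\ll q^{-\delta},\qquad
\|t_2\|_\infty\ll\|t_2\|_{u_d}.
$$
In particular
\begin{equation}\label{eq-linear}
\|t\|_{U_d}\ll\|t\|_{u_d}+q^{-\delta/2^d}.
\end{equation}
If $p>p_0$, then $t_2$ is a linear combination, with bounded
coefficients, of boundedly many polynomial phases of degree $<d$. The
number $p_0$ and all the bounds depend only on $(c,d,m,N)$.
\end{theorem}

In rank one there is an exact dichotomy in every characteristic.

\begin{corollary}[Sheaves of rank one]\label{cor-rank-one}
In the situation of Theorem~\ref{th-inverse}, suppose that $K$ has rank
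one. Then either $t$ agrees on its support with a polynomial phase of
degree $<d$, or $\|t\|_{U_d}^{2^d}\ll q^{-\delta}$. If $K$ has finite
order prime to $p$, the phase can be taken constant.
\end{corollary}

For the powers of a single automorphism we can reach the optimal
exponent. Say that $\sigma$ has \emph{height at most $H$} if
$\sigma^w(x)=x^{p^e}$ on $k$ for some integers $w,e$ with $1\leq w\leq H$
and $p^{|e|}\leq H$. The number of such automorphisms is bounded in terms
of $H$ alone.

\begin{theorem}[Functions that are almost as uniform as random ones]
\label{th-sharp}
Let $c,d,r\geq1$ and $\varepsilon>0$. There is $H$ such that the
following holds for every finite field $k$ and every automorphism
$\sigma$ of height greater than $H$. Let $f\in k[X_0,\ldots,X_r]$ be
absolutely irreducible, of degree at most $c$, and involve both $X_0$
and $X_r$. Let $\sh G$ be a geometrically irreducible middle-extension
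sheaf of weight $0$ on $\Aa^1$, of conductor at most $c$, which is
ramified at $0$. Then
$$
\varphi(x)=t_{\sh G}\bigl(f(x,\sigma x,\ldots,\sigma^rx)\bigr)
\qquad\text{satisfies}\qquad
\|\varphi\|_{U_d}^{2^d}\ll_{c,d,r,\varepsilon}q^{-1+\varepsilon}.
$$
\end{theorem}

\begin{example}
One may take for $t_{\sh G}$ a non-trivial multiplicative character, the
function $\psi(1/x)$ with $\psi$ non-trivial, the normalized Kloosterman
sum $\Kl$, or (for odd $p$) the normalized traces of the Legendre family
of elliptic curves. These correspond to the four examples
of~\cite[Th.~1.1]{fkm}. Thus the function $\Kl(x^{1+2^a+4^a}+x+1)$ on
$\Fp_{2^n}$ satisfies the bound of Theorem~\ref{th-sharp} for all but
$O_{d,\varepsilon}(1)$ values of $a$ modulo $n$. For a random function
the order of magnitude is $q^{-1}$.
\end{example}

\begin{remark}
We do not claim that $\delta$ is optimal in Theorem~\ref{th-inverse}.
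When $p$ is small and the rank exceeds one, we do not express $t_2$ as a
finite sum of phases. Over a prime field there are no automorphisms to
exploit, and the range of conductors in~\cite{fkm} is not extended.
\end{remark}

Equations involving $x$ and $x^{p^a}$ are the subject of Hrushovski's
twisted Lang--Weil estimates~\cite{hr}. Hils, Hrushovski, Ye and
Zou~\cite{hhyz} count their solutions in $\Fp_q$ when $q$ exceeds a large
power of $p^a$. When the automorphisms fix a large subfield, one can use
Weil descent instead, as Gillot~\cite{gillot} and Rojas-Le\'on and
Wan~\cite{rw} do to improve Weil's bound. Neither method covers, say,
$q=2^n$ with $n$ prime and $a$ arbitrary. Sum-product methods, going
back to Bourgain~\cite{bourgain}, treat additive characters of sparse
polynomials of large degree, but not general sheaves.

For arbitrary bounded functions on $\Fp_p^n$, the inverse theorem is due
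to Tao and Ziegler~\cite{tz}, and we use it for the finitely many primes
$p\leq p_0$. Quasipolynomial bounds in high characteristic have been
obtained by Mili\'cevi\'c~\cite{mil}, and polynomial bounds for $d=4$ by
Green and Peluse~\cite{gp}. These results concern a fixed $p$. A linear
bound such as~\eqref{eq-linear}, uniform in $p$, is false for general
functions.

The proof has three steps. First we write $k^N$ as the set of fixed
points of a $v$-th root of Frobenius acting on an affine space. Here $v$
is bounded, and is chosen by Dirichlet's theorem so that each $\sigma_j$
is close to a cyclic shift of the coordinates. The point is that $v$
need not divide $n$. (The cyclic construction is modelled on Weil
descent and on an argument of Faltings recorded in~\cite{wan}. Roots of
Frobenius are familiar from the Suzuki and Ree groups~\cite{dl}.) The
Betti numbers then drop to $q^\varepsilon$, but each cohomological
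degree is worth only $q^{1/(2v)}$, which is too little. In the second
step we use the cyclic symmetry to discard most constituents of the
sheaf, and show that the remaining non-constant ones lose a positive
proportion of all degrees. The third step is an induction on $d$
modelled on that of~\cite{fkm}.

\subsection*{Notation}
Throughout, $k$ has $q=p^n$ elements, and $\Ee$ denotes an average. All
cohomology is taken over $\bar k$. We write $\Fr_p$ and $\Fr_q$ for the
$\bar k$-morphisms that raise coordinates to the powers $p$ and $q$, and
$\tau_h$ for translation by $h$. The dual of a lisse sheaf $\sh A$ is
$\sh A^\vee$; the dual of an admissible sheaf is again extended by zero.
We put
$$
\Delta_h\varphi(x)=\varphi(x)\overline{\varphi(x+h)},\qquad
\Delta_h\sh A=\sh A\otimes\tau_h^*\sh A^\vee .
$$

\section{Preliminaries}\label{sec-prelim}

\subsection*{Gowers norms}
These are defined by $\|\varphi\|_{U_1}=|\Ee\varphi|$ and
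$\|\varphi\|_{U_{d+1}}^{2^{d+1}}=\Ee_h\|\Delta_h\varphi\|_{U_d}^{2^d}$.
They satisfy the triangle inequality, and
$\|\varphi\|_{U_d}^{2^d}\leq\Ee|\varphi|$ if $|\varphi|\leq1$. The
theorem of Tao and Ziegler~\cite{tz} states that $|\varphi|\leq1$ and
$\|\varphi\|_{U_d}\geq\eta$ imply $\|\varphi\|_{u_d}\gg_{p,d,\eta}1$.

For a sheaf $\sh A$ on an affine space $G$, the \emph{cube sheaf}
$\Box_d\sh A$ on $G^{d+1}$ is the tensor product, over
$\omega\in\{0,1\}^d$, of the pullbacks under
$(x,h_1,\ldots,h_d)\mapsto x+\omega\cdot h$ of $\sh A$ (if $|\omega|$ is
even) or $\sh A^\vee$ (if $|\omega|$ is odd).

\subsection*{Complexity}
Sawin, Forey, Fres\'an and Kowalski attach a number $\cx(K)$ to each
bounded constructible complex on an affine space over $\bar k$. It is
unchanged by automorphisms of $\bar k$, and on a point it is the sum of
the dimensions of the cohomology groups. We use the following facts
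from~\cite[Th.~6.8, Prop.~6.21, Th.~6.23, \S7]{qst}. The exponent $A$ and
the implied constants depend only on the dimensions of the spaces.
\begin{itemize}
\item[(C1)] We have $\cx(K\otimes K')\ll\cx(K)\cx(K')$, and the Verdier
dual of $K$ has complexity $\ll\cx(K)$.
\item[(C2)] If $f$ is a polynomial map of degree at most $D$, with
$D\geq1$, then $f^*$ and $Rf_!$ multiply complexity by $O(D^A)$.
\item[(C3)] A complex is lisse outside a hypersurface whose degree is
bounded in terms of its complexity.
\item[(C4)] Constant sheaves on locally closed sets of bounded degree,
Kummer and Artin--Schreier sheaves of rational functions of bounded
degree, and middle-extension sheaves on $\Aa^1$ of bounded conductor all
have bounded complexity.
\end{itemize}
The absolute Frobenius acts trivially on the \'etale site. Hence
$\Fr_p^*K$ is a conjugate of $K$ under an automorphism of $\bar k$, and
\begin{equation}\label{eq-frob-free}
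\cx(\Fr_p^*K)=\cx(K).
\end{equation}

\subsection*{Roots of Frobenius}
Write $\sigma_j(x)=x^{p^{a_j}}$. A \emph{model} for
$(\sigma_1,\ldots,\sigma_m)$ consists of an integer $v$ with
$1\leq v\leq n$ and integers $i_1,\ldots,i_m$. Put
$b_i=\lfloor in/v\rfloor$ for $i\in\Zz$. On $G=(\Aa^N)^{\Zz/v\Zz}$ define
an additive endomorphism $F$ by
$$
F(z)_{i+1}=z_i^{\,p^{b_{i+1}-b_i}},
$$
powers being taken coordinatewise. Then $F^v=\Fr_q$, and
$x\mapsto(x^{p^{b_i}})_i$ is a group isomorphism from $k^N$ to the set
$G^F$ of fixed points. We identify these two groups.

Let $e_{s,j}=a_j-b_{i_j-s}+n_0$, where $n_0$ is a multiple of $n$ for
which all $e_{0,j}$ are non-negative. For $s\geq0$ define
$\lambda_s\colon G\to(\Aa^N)^m$ by
$$
\lambda_s(z)=\bigl(z_{i_j-s}^{\,p^{e_{s,j}}}\bigr)_{1\leq j\leq m}.
$$
Then $\lambda_s=\lambda_0\circ F^s$, and
$\lambda_0(x)=(\sigma_1x,\ldots,\sigma_mx)$ for $x\in G^F$. The
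\emph{spread} of the model is $E=\max_{s,j,j'}|e_{s,j}-e_{s,j'}|$. From
the definition of $b_i$ we get
\begin{equation}\label{eq-spread}
vE\leq2\max_j|a_jv-i_jn|+v.
\end{equation}
Moreover $E=0$ if $v$ divides $n$ and $a_jv=i_jn$ for all $j$.

\begin{lemma}\label{lm-model}
For every $\eta>0$ there is a model with $v\ll_{m,\eta}1$ and
$p^{vE}\leq q^\eta$.
\end{lemma}

\begin{proof}
Let $M=\lceil3/\eta\rceil$. If $n<M^{m+1}$, take $v=n$ and $i_j=a_j$, so
that $E=0$. Otherwise Dirichlet's theorem gives $v\leq M^m\leq n/M$ and
integers $i_j$ with $|a_jv-i_jn|\leq n/M$. Then $vE\leq3n/M$
by~\eqref{eq-spread}.
\end{proof}

An \emph{$F$-sheaf} is a constructible sheaf $\sh A$ on $G_{\bar k}$ with
an isomorphism $\alpha\colon F^*\sh A\to\sh A$. Its trace function on
$G^F$ is $t_{\sh A}(z)=\Tr(\alpha_z)$. The $v$-th iterate of $\alpha$
makes $\sh A$ a Weil sheaf over $k$, and weights refer to this
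structure. Lisse $F$-sheaves on an $F$-stable open set are extended by
zero. We have the trace formula
\begin{equation}\label{eq-trace}
\sum_{z\in G^F}t_{\sh A}(z)=\sum_i(-1)^i\Tr\bigl(F\mid H^i_c(G,\sh A)\bigr).
\end{equation}
This is a case of Varshavsky's form~\cite[Th.~2.3.2]{var} of Fujiwara's
theorem. That result gives the formula for any constructible sheaf on a
proper variety and any endomorphism $\Fr_p\circ F_0$, where the variety
and $F_0$ are defined over $\Fp_p$. (The ramification bound in
\emph{loc.\ cit.} equals $1$ for the graph of a morphism.) Our $F$
extends to $(\mathbf{P}^1)^{Nv}$, and has this shape because
$b_{i+1}-b_i\geq1$.

For a sheaf $K$ on $(\Aa^N)^m$ over $k$, put $\sh K_s=\lambda_s^*K$ and
define the \emph{cyclic sheaf}
$$
C(K)=\sh K_0\otimes\cdots\otimes\sh K_{v-1}.
$$
We have $F^*\sh K_s=\sh K_{s+1}$ and
$\sh K_v=\Fr_q^*\sh K_0\simeq\sh K_0$. Permuting the factors cyclically
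therefore makes $C(K)$ an $F$-sheaf, whose Weil structure is the natural
one.

\begin{lemma}\label{lm-cyclic}
Let $K$ be mixed of weights $\leq0$.
\begin{enumerate}
\item The trace function of $C(K)$ is the function~\eqref{eq-twisted}.
\item The eigenvalues of $F$ on $H^i_c(G,C(K))$ have modulus at most
$q^{i/(2v)}$.
\item The sheaf $\sh K_s$ is the pullback under
$z\mapsto(z_{i_j-s})_j$ of a sheaf of complexity
$\ll_{m,N}p^{AE}\cx(K)$, where $A=A(m,N)$. Consequently
$$
\sum_i\dim H^i_c(G,C(K))\ll_{m,N,v}p^{AvE}\cx(K)^v.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
At a fixed point, $\alpha$ is the map
$y_0\otimes\cdots\otimes y_{v-1}\mapsto
Ty_{v-1}\otimes y_0\otimes\cdots\otimes y_{v-2}$, where $T$ is the
Frobenius on the stalk of $\sh K_0$. Its trace is $\Tr(T)$, which
proves (1). Part (2) is Deligne's theorem~\cite[3.3.1]{weilii} applied
to $F^v=\Fr_q$. For (3), write $(y_j)\mapsto(y_j^{p^{e_{s,j}}})$ as a map
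of degree at most $p^E$ followed by a power of $\Fr_p$. Then
use~\eqref{eq-frob-free}, (C2) and (C1).
\end{proof}

\section{Refined structural results}\label{sec-refined}

Let $K$ be admissible, and lisse on $\{g\neq0\}$. Then $C(K)$ is the
extension by zero of a lisse sheaf of weight $0$ on the $F$-stable open
set
$$
U=\{z\in G\mid g(\lambda_s(z))\neq0\text{ for }0\leq s<v\}.
$$
If $U$ is empty then $t=0$, so we assume that it is not. On $U$, the
sheaf $C(K)$ is geometrically semisimple~\cite[3.4.1]{weilii}. A
\emph{piece} of $C(K)$ is a subquotient in the category of lisse
$F$-sheaves on $U$. For a piece $\sh A$, let $\mu(\sh A)$ be the trace of
$F$ on the geometric invariants $H^0(U,\sh A)$.

\begin{theorem}[Riemann Hypothesis for twisted sums]\label{th-rh}
Let $K$ be admissible of size at most $c$, and fix a model. For every
piece $\sh A$ of $C(K)$,
$$
\Ee_{z\in G^F}\,t_{\sh A}(z)=\mu(\sh A)+O\bigl(p^{AvE}q^{-1/(2m^4)}\bigr).
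$$
The proportion of points of $G^F$ outside $U$ is bounded by the same
error term. Here $A=A(m,N)$, and the implied constant depends only on
$(c,m,N,v)$.
\end{theorem}

What matters is that the saving $q^{-1/(2m^4)}$ does not depend on $v$.
The second ingredient describes the sheaves whose cube has a main term.

\begin{theorem}[Geometric inverse theorem]\label{th-geometric}
Let $\sh E$ be a geometrically irreducible lisse $F$-sheaf of weight $0$
on $U$, and suppose that $\Box_d\sh E$ has non-zero geometric invariants
on the open set where it is lisse. Then $\sh E$ extends to a lisse
$F$-sheaf of weight $0$ on $G$, whose geometric monodromy group is a
finite $p$-group. The trace function $\varphi$ of this extension
satisfies
\begin{equation}\label{eq-dual}
|\Ee\,\gamma\bar\varphi|\leq\rank(\sh E)\,\|\gamma\|_{U_d}
\qquad\text{for all }\gamma\colon G^F\to\Cc.
\end{equation}
If $\sh E$ has rank one, $\varphi$ is a polynomial phase of degree $<d$.
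\end{theorem}

These theorems are proved in Sections~\ref{sec-rh}
and~\ref{sec-geometric}. We first deduce the results of the
introduction from them, apart from Theorem~\ref{th-sharp}. We need a
variant of an observation of~\cite{fkm}.

\begin{lemma}\label{lm-simple}
A simple lisse $F$-sheaf that is geometrically semisimple either is
geometrically irreducible or has trace function zero.
\end{lemma}

\begin{proof}
Since $F$ is a universal homeomorphism, $F^*$ is an equivalence, and
$\alpha$ permutes the geometric isotypic components. It does so
transitively, by simplicity. If there are several components, the trace
is zero. Otherwise the sheaf is $\sh E\otimes M$, with $\sh E$
irreducible and $M$ a vector space, and $\alpha=\alpha_0\otimes T$. An
eigenvector of $T$ gives a subobject, so $\dim M=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-inverse}]
We may assume that $q$ is large, since otherwise $t_2=0$ will do. The
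sheaves $K\otimes K^\vee$ and $\Box_dK$ are admissible of bounded size;
we view the latter on $(\Aa^{N(d+1)})^m$. As $F$ and the $\lambda_s$ are
additive, we have, for any model,
$$
C(K\otimes K^\vee)=C(K)\otimes C(K)^\vee,\qquad
C(\Box_dK)=\Box_dC(K).
$$
By Lemma~\ref{lm-model}, we can choose a model with $v$ bounded for
which the error term in Theorem~\ref{th-rh} is $O(q^{-\delta})$ for all
three of $K$, $K\otimes K^\vee$ and $\Box_dK$. Let $R$ be a bound for the
rank of $C(K)$, depending only on $(c,d,m,N)$.

Take a composition series of $C(K)$ and apply Lemma~\ref{lm-simple}. Two
$F$-structures of weight $0$ on a geometrically irreducible sheaf differ
by a scalar of modulus $1$. Hence
$$
t=\sum_i\beta_i\,t_{\sh E_i},\qquad|\beta_i|\leq R,\qquad
\sum_i\rank(\sh E_i)\leq R,
$$
where the $\sh E_i$ are geometrically irreducible pieces, no two of them
geometrically isomorphic. Let $S$ be the set of $i$ for which
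$\Box_d\sh E_i$ has non-zero invariants. For $i\in S$, let $\varphi_i$
be the extended trace function of Theorem~\ref{th-geometric}. Put
$$
t_2=\sum_{i\in S}\beta_i\varphi_i,\qquad t_1=t-t_2.
$$

For $i\notin S$, Theorem~\ref{th-rh} applied to the piece
$\Box_d\sh E_i$ gives $\|t_{\sh E_i}\|_{U_d}^{2^d}\ll q^{-\delta}$. The
rest of $t_1$ is bounded and supported outside $U$, on a set of density
$O(q^{-\delta})$. This proves the bound for $t_1$.

Suppose $t_2\neq0$, and let $\beta=|\beta_{i_0}|$ be the largest of the
$|\beta_i|$ with $i\in S$. Then $\|t_2\|_\infty\leq R\beta$. By Schur's
lemma and Theorem~\ref{th-rh} for the pieces
$\sh E_i\otimes\sh E_j^\vee$, the $\varphi_i$ are orthonormal up to
$O(q^{-\delta})$. Therefore
\begin{equation}\label{eq-half}
|\Ee\,t_2\bar\varphi_{i_0}|\geq\beta/2.
\end{equation}
For $i\in S$ the rank of $\sh E_i$ is a power of $p$, being the degree of
an irreducible representation of a $p$-group. If $p>R$, it equals $1$.
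Then all the $\varphi_i$ are polynomial phases of degree $<d$,
and~\eqref{eq-half} gives $\|t_2\|_{u_d}\geq\beta/2$. If $p\leq R$,
then~\eqref{eq-dual} and~\eqref{eq-half} show that $t_2/(R\beta)$, which
is bounded by $1$, has $U_d$-norm at least $1/(2R^2)$. The theorem of
Tao and Ziegler gives $\|t_2\|_{u_d}\gg\beta$.

Finally~\eqref{eq-linear} follows from
$\|t\|_{U_d}\leq\|t_1\|_{U_d}+\|t_2\|_\infty$ and
$\|t_2\|_{u_d}\leq\|t\|_{u_d}+\|t_1\|_{U_d}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rank-one}]
With the same model, $C(K)$ has rank one. If its cube has no invariants,
use Theorem~\ref{th-rh}. Otherwise use Theorem~\ref{th-geometric}. In
the latter case, if the order of $K$ is prime to $p$, then $C(K)$ is
geometrically trivial, so $t$ is constant on $U\cap G^F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-explicit}]
Each monomial is a product of at most $c$ Galois conjugates of $x$. So
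the four polynomials are polynomials of degree at most $c$ in
$\sigma_1x,\ldots,\sigma_mx$, for suitable automorphisms with
$m\leq4c^2$. By (C1) and (C4), $\varphi$ is zero or is a twisted trace
function of rank one and bounded size. Apply
Corollary~\ref{cor-rank-one}.
\end{proof}

\section{Proof of the Riemann Hypothesis for twisted sums}\label{sec-rh}

We prove Theorem~\ref{th-rh}. The sheaf $\sh K_s$ involves only the
variables $z_i$ with $i$ in the \emph{window}
$W_s=\{i_1-s,\ldots,i_m-s\}\subset\Zz/v\Zz$.

\emph{Step 1: points outside $U$.} At a fixed point all the $\lambda_s$
agree. A fixed point outside $U$ therefore lies in
$$
Z=\{z\mid g(\lambda_s(z))=0\text{ for all }s\}.
$$
No $g\circ\lambda_s$ is zero, since $U$ is not empty. One can choose at
least $v/m^2$ pairwise disjoint windows, so $\dim Z\leq Nv-v/m^2$. The
constant sheaf on $Z$ is the cyclic sheaf of the constant sheaf on
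$\{g=0\}$. By~\eqref{eq-trace} and Lemma~\ref{lm-cyclic},
$|Z\cap G^F|\ll p^{AvE}q^{N-1/m^2}$.

\emph{Step 2: use of the cyclic symmetry.} Let $\pi_i$ be the projection
that forgets $z_i$. Say that a lisse sheaf on a dense open set is
\emph{constant in direction $i$} if it is constant on the geometric
generic fibre of $\pi_i$. Equivalently, it is generically a pullback
under $\pi_i$. The Galois group of that fibre is normal in the absolute
Galois group of $\bar k(G)$. So an irreducible sheaf that is not constant
in direction $i$ has neither invariants nor coinvariants on that fibre.

A sheaf that is constant in every direction is constant. Indeed, it is
generically the pullback of its restriction to a general slice
$z_0=\text{constant}$. This restriction is constant in all the remaining
directions, and we conclude by induction.

For $J\subset\Zz/v\Zz$, let $\sh A_J$ be the sum of the geometrically
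irreducible subsheaves of $\sh A$ that are constant in direction $i$
exactly when $i\in J$. Then $\sh A=\bigoplus_J\sh A_J$. Now $F^*\sh E$ is
constant in direction $i$ if and only if $\sh E$ is constant in
direction $i+1$. Hence $\alpha$ maps $F^*\sh A_J$ onto $\sh A_{J-1}$. At
a fixed point, only the sets with $J=J-1$ contribute to the trace, and
these are $\emptyset$ and $\Zz/v\Zz$. The second gives the constant part
of $\sh A$. Thus
\begin{equation}\label{eq-two-types}
t_{\sh A}(z)=\mu(\sh A)+t_{\sh A_\emptyset}(z),\qquad z\in U\cap G^F.
\end{equation}

\emph{Step 3: vanishing of cohomology.} We claim that
\begin{equation}\label{eq-vanishing}
H^j_c(U,\sh A_\emptyset)=0\qquad\text{for }j>2Nv-v/m^4.
\end{equation}
Let $D=\{i_j-i_{j'}\mid1\leq j,j'\leq m\}$. The union of the windows
that contain $i$ is $i+D$. Choose a maximal set $I\subset\Zz/v\Zz$ for
which the sets $i+D$, $i\in I$, are disjoint. Since $|D-D|\leq m^4$, we
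have $|I|\geq v/m^4$. No window contains two elements of $I$, so
$$
C(K)=\sh R\otimes\bigotimes_{i\in I}\sh L_i,\qquad
\sh L_i=\bigotimes_{s\,:\,i\in W_s}\sh K_s,
$$
where $\sh R$ involves no $z_i$ with $i\in I$.

View $\sh L_i$ as a sheaf in the variables indexed by $i+D$. Write it
geometrically as $\sh L_i'\oplus\sh L_i''$, where $\sh L_i''$ collects
the constituents that are constant in direction $i$. Expand the tensor
product. A term containing a factor $\sh L_i''$ is constant in direction
$i$. Therefore $\sh A_\emptyset$ is geometrically isomorphic to a direct
summand of
$$
\sh B=\sh R\otimes\bigotimes_{i\in I}\sh L_i'.
$$

Consider the cohomology with compact support of $\sh L_i'$ in the
variable $z_i$. Its top group, of degree $2N$, vanishes on the geometric
generic fibre, where there are no coinvariants. So it vanishes outside a
proper closed subset $Y_i$ of the space of the variables indexed by
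$(i+D)\smallsetminus\{i\}$.

Now project $G$ by forgetting all $z_i$ with $i\in I$. Stratify the base
according to the set $T$ of those $i\in I$ for which the point lies over
$Y_i$. The $Y_i$ involve disjoint sets of variables, so this stratum has
dimension at most $N(v-|I|)-|T|$. By the K\"unneth formula, the fibres
over it have cohomology in degrees at most $2N|I|-(|I|-|T|)$. The stratum
thus contributes to $H^*_c(G,\sh B)$ only in degrees at most
$$
2N(v-|I|)-2|T|+2N|I|-|I|+|T|\leq2Nv-|I|.
$$
This proves~\eqref{eq-vanishing}.

\emph{Step 4: conclusion.} The sheaf $\sh A_\emptyset$ is a piece of
$C(K)$. By geometric semisimplicity, its cohomology is an
$F$-equivariant subquotient of that of $C(K)$. The trace formula,
Lemma~\ref{lm-cyclic} and~\eqref{eq-vanishing} give
$$
\sum_{z\in G^F}t_{\sh A_\emptyset}(z)\ll p^{AvE}q^{N-1/(2m^4)}.
$$
Together with~\eqref{eq-two-types} and Step 1, this proves the
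theorem.\qed

\section{Proof of the geometric inverse theorem}\label{sec-geometric}

An induction that discards a proper subvariety of shifts $h$ is not
available here, because such a subvariety might contain all of $G^F$. We
therefore work with a property that holds for \emph{every} shift.

Let $\Omega\supset\bar k$ be an uncountable algebraically closed field.
In the next two lemmas, a sheaf means a semisimple lisse sheaf on a
dense open subset of $G_\Omega$, and we allow this subset to shrink. Each
such sheaf is defined over a countable algebraically closed subfield
$\kappa$, and $G(\Omega)$ contains points that are generic over $\kappa$.

Let $\sh P_0$ be the class of constant sheaves. For $j\geq1$, let
$\sh P_j$ be the class of sheaves all of whose irreducible constituents
$\sh E$ satisfy $\Delta_h\sh E\in\sh P_{j-1}$ for every $h\in G(\Omega)$.
These classes are stable under direct sums, summands, duals,
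translations and automorphisms of $\Omega$. By induction they are also
stable under tensor products: if $\sh E\subset\sh E_1\otimes\sh E_2$,
then $\Delta_h\sh E$ is a summand of
$\Delta_h\sh E_1\otimes\Delta_h\sh E_2$.

\begin{lemma}\label{lm-cube}
Let $\sh E_\omega$, for $\omega\in\{0,1\}^d$, be irreducible sheaves. If
$\bigotimes_\omega\sh E_\omega(x+\omega\cdot h)$ has non-zero invariants
on a dense open subset of $G^{d+1}$, then $\sh E_0\in\sh P_{d-1}$.
\end{lemma}

\begin{proof}
For $d=1$ the sheaf is the external product of $\sh E_0$ and $\sh E_1$
in the coordinates $(x,x+h)$, so $\sh E_0$ is constant.

Let $d\geq2$, let $\kappa$ be a common field of definition, and let
$\eta$ be generic over $\kappa$. Restrict to $h_d=\eta$ and decompose the
sheaves at the $2^{d-1}$ vertices into irreducible ones. Some choice of
constituents has invariants. By induction, some constituent of
$$
\sh A_\eta=\sh E_0\otimes\tau_\eta^*\sh E',\qquad
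\sh E'=\sh E_{(0,\ldots,0,1)},
$$
lies in $\sh P_{d-2}$. But $\sh A_\eta$ is the geometric generic fibre,
over $h$, of the irreducible sheaf $\sh E_0(x)\otimes\sh E'(x+h)$. By
Clifford's theorem, its constituents are conjugate under automorphisms
of $\Omega$ over $\kappa(\eta)$. Hence $\sh A_\eta\in\sh P_{d-2}$ for
every generic $\eta$.

Given any $h\in G(\Omega)$, choose $\eta$ generic over $\kappa(h)$. Then
$$
\sh A_\eta\otimes\tau_h^*\sh A_{\eta-h}^\vee\simeq
\Delta_h\sh E_0\otimes\End(\tau_\eta^*\sh E')
$$
lies in $\sh P_{d-2}$, and so does its summand $\Delta_h\sh E_0$.
\end{proof}

\begin{lemma}\label{lm-p-group}
A sheaf in $\sh P_j$ extends to a lisse sheaf on $G$, and its monodromy
group is a finite $p$-group.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=0$ being clear. Let $\sh E\in\sh P_j$
be irreducible and defined over $\kappa$, and let $\eta$ be generic over
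$\kappa$. If $\sh E$ were ramified along a prime divisor, that divisor
would be defined over $\kappa$, and $\tau_\eta^*\sh E$ would be
unramified along it. Then $\Delta_\eta\sh E\in\sh P_{j-1}$ would be
ramified, which is impossible. By purity of the branch locus, $\sh E$ is
lisse on $G$.

Since $\End(\sh E)=\Delta_0\sh E$ lies in $\sh P_{j-1}$, the projective
monodromy group of $\sh E$ is a finite $p$-group. So the rank of $\sh E$
is a power of $p$, and it suffices to show that $\det\sh E$ has $p$-power
order.

We have $\det\sh E\in\sh P_j$, so $\Delta_\eta\det\sh E$ has some order
$p^s$. Then $\sh L=(\det\sh E)^{\otimes p^s}$ satisfies
$\tau_\eta^*\sh L\simeq\sh L$. Hence $\sh L(x+h)\otimes\sh L(x)^\vee$ is
generically the pullback of a sheaf in $h$. Setting $x=\eta$ shows that
this sheaf is $\sh L$. Thus $\sh L(x+h)\simeq\sh L(x)\otimes\sh L(h)$,
first generically and then on all of $G^2$. It follows that
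$\sh L^{\otimes p}$ is the pullback of $\sh L$ under multiplication by
$p$. This map is zero, so $\sh L^{\otimes p}$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-geometric}]
By the two lemmas, $\sh E$ lies in $\sh P_{d-1}$ and extends to $G$, with
monodromy a finite $p$-group. The isomorphism $\alpha$ extends because
$G$ is normal, and the extension has weight $0$
by~\cite[1.8.10]{weilii}.

We prove~\eqref{eq-dual}, by induction on $d$, for all geometrically
irreducible lisse $F$-sheaves of weight $0$ on $G$ that lie in
$\sh P_{d-1}$. For $d=1$, the function $\varphi$ is a constant of modulus
$1$. Let $d\geq2$ and $h\in G^F$. Then $\tau_h$ commutes with $F$, so
$\Delta_h\sh E$ is an $F$-sheaf of weight $0$ with trace function
$\Delta_h\varphi$. It lies in $\sh P_{d-2}$. Lemma~\ref{lm-simple} and
the induction hypothesis, applied to its simple subquotients, give
$$
|\Ee\,\Delta_h\gamma\,\overline{\Delta_h\varphi}|\leq
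\rank(\sh E)^2\,\|\Delta_h\gamma\|_{U_{d-1}}.
$$
Averaging over $h$ and using H\"older's inequality, we get
$$
|\Ee\,\gamma\bar\varphi|^2\leq
\rank(\sh E)^2\,\Ee_h\|\Delta_h\gamma\|_{U_{d-1}}\leq
\rank(\sh E)^2\,\|\gamma\|_{U_d}^2.
$$

If $\sh E$ has rank one, then $|\varphi|=1$ and each
$\Delta_{h_1}\cdots\Delta_{h_{d-1}}\sh E$ is geometrically constant. So
each $\Delta_{h_1}\cdots\Delta_{h_{d-1}}\varphi$ is a constant function,
and $\varphi$ is a polynomial phase of degree $<d$.
\end{proof}

\section{Square-root cancellation}\label{sec-sharp}

In this section $N=1$ and the automorphisms are
$1,\sigma,\ldots,\sigma^r$, where $r\geq1$ and $\sigma(x)=x^{p^a}$. We
write $\tilde x=(x,\sigma x,\ldots,\sigma^rx)$. Points of $\Aa^{r+1}$ are
written $(x,w,y)$ with $w\in\Aa^{r-1}$.

We use models with $a_j=ja$ and $i_j=ju$ for $0\leq j\leq r$, where $u$
is coprime to $v$ and $v>r$. In the coordinates $y_i=z_{iu}$, the cyclic
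sheaf is then a closed chain
\begin{equation}\label{eq-chain}
C(K)=\bigotimes_{i\in\Zz/v\Zz}K_i(y_i,\ldots,y_{i+r}).
\end{equation}
Each $K_i$ is the pullback of $K$ under a map that raises each
coordinate to a power of $p$. We now allow $v$ to be unbounded.

\begin{lemma}\label{lm-chain}
Given $c,r,\varepsilon$, there is $H$ with the following property. If
$\sigma$ has height greater than $H$, there is such a model with
$r/v\leq\varepsilon$ in which, for every sheaf $K$ of complexity at most
$c$, the sum of the Betti numbers of $C(K)$ is at most $q^\varepsilon$.
\end{lemma}

\begin{proof}
Let $\pi,\pi'\colon\Aa^{r+1}\to\Aa^r$ forget the last and the first
coordinate. For $\xi\in\Aa^r(\bar k)$, let $\sh M_0$ be the skyscraper
sheaf of rank one at $\xi$, and put
\begin{equation}\label{eq-transfer}
\sh M_{i+1}=R\pi'_!(\pi^*\sh M_i\otimes K_i).
\end{equation}
The stalk of $\sh M_v$ at $\xi$ is the cohomology of $C(K)$ on the fibre
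$(y_0,\ldots,y_{r-1})=\xi$. We can run the recursion with $\xi$ as a
variable, and then restrict to the diagonal. All the spaces involved have
dimension at most $2r+1$. So (C1), (C2) and Lemma~\ref{lm-cyclic}(3)
bound the sum of the Betti numbers by $(Bp^{AE})^v$, where $A$ and $B$
depend only on $(c,r)$.

Let $L>r$ and $P$ be integers, large in terms of $(c,r,\varepsilon)$. If
$p\geq P$, let $v$ be the order of $\sigma$ and $u=av/n$. Then $v>H$ and
$E=0$, and $B^v\leq B^n\leq q^\varepsilon$.

If $p<P$, consider the lattice of all vectors $(v,av-un)$ with
$(v,u)\in\Zz^2$. It has covolume $n$. By the height assumption, its
non-zero vectors have length at least $H'=\log H/\log P$. So it has a
basis $\ell_1,\ell_2$ of vectors of length $O(n/H')$, and we may assume
that the first coordinate of $\ell_1$ is not zero. One of the primitive
vectors $\pm\ell_2\pm L\ell_1$ has first coordinate $v\geq L$. For $H$
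large, its length is at most $n/L$. The corresponding $u$ is coprime to
$v$, and~\eqref{eq-spread} gives $vE\leq(2r+1)n/L$. Hence
$(Bp^{AE})^v\leq q^\varepsilon$.
\end{proof}

\begin{lemma}\label{lm-zeros}
Let $g\in\bar k[X_0,\ldots,X_r]$ be non-zero, of degree at most $c$. If
the height of $\sigma$ is large in terms of $(c,r,\varepsilon)$, then
$g(\tilde x)=0$ for at most $O_{c,r,\varepsilon}(q^\varepsilon)$ elements
$x\in k$.
\end{lemma}

\begin{proof}
Expanding the coefficients in a basis over $k$, we may assume that they
lie in $k$. We use induction on the degree, constants being trivial. Let
$X_s$ be the last variable that occurs in $g$, and let $g_1$ be the
leading coefficient of $g$ in $X_s$. The solutions with
$g_1(\tilde x)=0$ are counted by induction.

Let $K$ be the constant sheaf on $\{g=0,\ g_1\neq0\}$, extended by zero.
On the support of~\eqref{eq-chain}, each coordinate is determined, up to
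finitely many choices, by the $s$ preceding ones. So this support has
dimension at most $r$. By~\eqref{eq-trace} and Lemmas~\ref{lm-cyclic}
and~\ref{lm-chain}, there are at most $q^{\varepsilon+r/v}\leq
q^{2\varepsilon}$ remaining solutions. Replace $\varepsilon$ by
$\varepsilon/2$.
\end{proof}

\begin{proposition}\label{pr-sqrt}
Let $K$ be admissible of size at most $c$ on $\Aa^{r+1}$. Suppose that,
at a geometric generic point $(w,y,y')$, the sheaves $K(\cdot,w,y)$ and
$K(\cdot,w,y')$ on $\Aa^1$ have no common generic irreducible
constituent. If the height of $\sigma$ is large in terms of
$(c,r,\varepsilon)$, then
$$
\sum_{x\in k}t_K(\tilde x)\ll_{c,r,\varepsilon}q^{1/2+\varepsilon}.
$$
\end{proposition}

\begin{proof}
The groups $H^2_c(\Aa^1,K(\cdot,w,y)\otimes K^\vee(\cdot,w,y'))$ are the
stalks of a sheaf of bounded complexity, defined over $k$, which
vanishes generically. By (C3), its support lies in the zero set of a
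non-zero polynomial $Q(w,y,y')$ over $k$ of bounded degree. View $Q$ as a
polynomial in $(y,y')$, and let $g_2(w)$ be a non-zero coefficient. By
Lemma~\ref{lm-zeros}, we may replace $K$ by zero where $g_2(w)=0$. Then
$K$ has the following property:
\begin{itemize}
\item[$(*)$] for each $w\in\bar k^{r-1}$ and each constructible sheaf
$\sh H$ on $\Aa^1$, the group $H^2_c(\Aa^1,\sh H\otimes K(\cdot,w,y))$
vanishes for all but finitely many $y\in\bar k$.
\end{itemize}
Indeed, otherwise $g_2(w)\neq0$, and one irreducible sheaf is a
constituent of $K(\cdot,w,y)$ for all $y$ in an infinite set $Y$. These
sheaves are generically pure, hence semisimple. So $Q(w,\cdot,\cdot)$
vanishes on $Y\times Y$, which is absurd. Each $K_i$ inherits $(*)$.

We claim that the complexes~\eqref{eq-transfer} satisfy
\begin{equation}\label{eq-support}
\dim\supp\sh H^j(\sh M_i)\leq i-j,
\end{equation}
where a negative dimension means that the set is empty. This is clear
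for $i=0$. For the inductive step it suffices to show that, if a sheaf
$\sh H$ on $\Aa^r$ has support of dimension $D$, then
$R^b\pi'_!(\pi^*\sh H\otimes K_i)$ has support of dimension at most
$D+1-b$. This is clear for $b=0$. For $b\geq1$, the stalk at $(w,y)$
vanishes unless the support of $\sh H$ has a one-dimensional fibre over
$w$. Such $w$ form a set of dimension at most $D-1$, which settles
$b=1$. For $b=2$, property $(*)$ leaves finitely many $y$ for each such
$w$. This proves~\eqref{eq-support}.

Thus $\sh M_v$ has no cohomology in degrees above $v$, for any $\xi$. By
the Leray spectral sequence, $H^j_c(G,C(K))=0$ for $j>v+2r$.
By~\eqref{eq-trace} and Lemmas~\ref{lm-cyclic} and~\ref{lm-chain}, the sum
is at most $q^{\varepsilon}q^{1/2+r/v}\leq q^{1/2+2\varepsilon}$ in
modulus. Replace $\varepsilon$ by $\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-sharp}]
We start from
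\begin{equation}\label{eq-last}
\|\varphi\|_{U_d}^{2^d}=\Ee_{h\in k^{d-1}}
\bigl|\Ee_x\,\Delta_{h_1}\cdots\Delta_{h_{d-1}}\varphi(x)\bigr|^2.
\end{equation}
Let $S\in k[T]$ be the monic squarefree polynomial whose roots are the
singularities of $\sh G$ in $\Aa^1$. For $\omega\in\{0,1\}^{d-1}$, put
$f_\omega(X)=f(X+\widetilde{\omega\cdot h})$. Call $h$ \emph{bad} if $f$
divides $S(f_\omega)$ for some $\omega\neq0$.

Fix a zero $X_*$ of $f$ over $\bar k$. If $h$ is bad, then
$\widetilde{\omega\cdot h}$ is a zero of the non-zero polynomial
$S(f(X_*+X))$ for some $\omega\neq0$. By Lemma~\ref{lm-zeros}, the bad
$h$ have density $O(q^{-1+\varepsilon})$.

Suppose that $h$ is not bad. Let $K$ be the tensor product of the sheaves
$f_\omega^*\sh G$, dualized for $|\omega|$ odd, on the open set where no
$S(f_\omega)$ vanishes. Its extension by zero is admissible of bounded
size. By Lemma~\ref{lm-zeros}, the sum over $x$ in~\eqref{eq-last} is
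$\sum_xt_K(\tilde x)+O(q^\varepsilon)$. It remains to check the
hypothesis of Proposition~\ref{pr-sqrt}.

Let $(w,y,y')$ be generic, and put $\rho(X)=f(X,w,y)$. This polynomial is
irreducible over $\bar k(w,y)$, so all its roots have the same
multiplicity, which is a power of $p$. Up to a universal homeomorphism,
$\rho$ is therefore finite \'etale above a neighbourhood of $0$. We have
$K(\cdot,w,y)=\rho^*\sh G\otimes\sh N$ generically. This sheaf is
semisimple, and $\sh N$ is unramified at the roots of $\rho$ because $h$
is not bad.

Every constituent $\sh E$ of $K(\cdot,w,y)$ is ramified at some root of
$\rho$. Indeed, by adjunction $\sh G$ is generically a quotient of
$\rho_*(\sh E\otimes\sh N^\vee)$, which would otherwise be unramified at
$0$.

On the other hand, the singularities of $K(\cdot,w,y')$ are algebraic
over $\bar k(w,y')$. A root of $\rho$ is algebraic over $\bar k(w,y)$. If
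it were also algebraic over $\bar k(w,y')$, it would be algebraic over
$\bar k(w)$. Then $f$ would divide a non-zero polynomial not involving
$X_r$, contrary to our assumption. So the two sheaves have no common
constituent.

Proposition~\ref{pr-sqrt} now bounds each term of~\eqref{eq-last} with
$h$ not bad by $O(q^{-1+2\varepsilon})$. Replacing $\varepsilon$ by
$\varepsilon/2$ finishes the proof.
\end{proof}

\end{document}
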